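\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hscale=0.72,vscale=0.76]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\Un{\mathbf{1}}
\newcommand\ee{\mathbf{e}}
\newcommand\ii{\mathrm{i}}
\newcommand\rd{\mathrm{d}}
\newcommand\ve{\varepsilon}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fN{\mathfrak{N}}
\newcommand\sA{\mathsf{A}}
\DeclareMathOperator\Cyl{Cyl}
\DeclareMathOperator\Leb{Leb}
\DeclareMathOperator\odd{odd}
\DeclareMathOperator\re{Re}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
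\theoremstyle{definition}
\newtheorem{rema}{Remark}
\allowdisplaybreaks

\title[The digits of the binary Kempner sum]{The binary Kempner sum is not
  normal: block frequencies of the Erd\H{o}s--Borwein constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The harmonic sum over the integers with no digit $0$ in radix $2$ is the
  Erd\H{o}s--Borwein constant $E=\sum_{n\geq1}1/(2^n-1)$. We prove that every
  binary block has a positive limiting frequency among the digits of $E$, and
  we determine these frequencies. They are the cylinder masses of a singular
  measure, the law of a radix expansion with independent compound Poisson
  coefficients. Zeros are more frequent than ones. Thus $E$ is not normal, nor
  even simply normal, in base $2$, which settles a problem studied by Bailey
  and Crandall. A singular digit law is obtained likewise for every non-trivial
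  integer combination of the sums $\sum_{n\geq1}1/(2^{an}-1)$, $a\geq1$.
\end{abstract}

\maketitle

\section{Introduction}

Given a radix $b\geq2$, a non-empty word $w$ on its digits and an integer
$k\geq0$, let $I(b,w,k)$ be the sum of the reciprocals of the positive integers
whose representation contains exactly $k$ occurrences of $w$. These series go
back to Kempner \cite{kempner} and Irwin \cite{irwin}. They usually converge
very slowly, and much of their literature aims at computing their digits.
Burnol \cite{burnolmodal,burnolkempner} has recently given exact modal
expansions, together with geometrically convergent schemes, for all
$(b,w,k)$.

Such formulas deliver any number of digits, but they do not tell how the digits
are distributed. We answer this question for the simplest irrational members of
the family. Put
\begin{equation}\label{eq:Ea}
  E_a=\sum_{n\geq1}\frac1{2^{an}-1}\quad(a\geq1),\qquad E=E_1=1.606695\ldots
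\end{equation}
The number $E$ is the \emph{Erd\H{o}s--Borwein constant}. Listing the
admissible integers gives
\begin{equation}\label{eq:irwin}
  I(2,0,0)=I(2,10,0)=E,\qquad I(2,01,0)=2E,\qquad I(2,1,2)=2E_1-4E_2 .
\end{equation}

Here is our result in the case of $E$. We write $k_w(v)$ for the number of
occurrences of $w$ in a word $v$, and $\Cyl_w$ for the set of numbers in
$[0,1)$ whose binary expansion starts with $w$.

\begin{theo}[Block frequencies of the binary Kempner sum]\label{thm:intro}
  Let $E=1.\delta_1\delta_2\delta_3\ldots$ in radix $2$. There is a singular
  probability measure $\nu$ on $[0,1)$, without atoms, such that for every
  non-empty binary word $w$
  \begin{equation}
    \lim_{x\to\infty}\frac{k_w(\delta_1\dots\delta_x)}{x}=\nu(\Cyl_w)>0 .
  \end{equation}
  If $\gamma_c$ is the density of the integers whose number of divisors has odd
  part $c$, then for every $h\in\ZZ$
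  \begin{equation}
    \int_0^1 e^{2\pi\ii hy}\,\rd\nu(y)
    =\exp\Bigl(\sum_{c\ \mathrm{odd}}\gamma_c\sum_{j\geq1}
      \bigl(e^{2\pi\ii hc/2^j}-1\bigr)\Bigr).
  \end{equation}
  Moreover $\nu(\Cyl_0)>\frac12$. In particular $E$ is not simply normal in
  base $2$.
\end{theo}

The general statement, which covers all the sums in Equation~\eqref{eq:irwin},
is Theorem~\ref{thm:main} in Section~\ref{sec:main}. The excess of zeros is
Proposition~\ref{prop:bias}. We obtain nothing about those Kempner--Irwin sums,
such as $I(10,9,0)$, for which no expression in terms of the $E_a$ is
available.

Erd\H{o}s \cite{erdos48} proved that $E$ is irrational by using congruences to
produce long runs of zeros, and Borwein \cite{borwein} gave an analytic proof.
Bailey and Crandall \cite{baileycrandall} studied the normality of $E$ in base
$2$ and gave a necessary and sufficient condition for it. Crandall
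\cite{crandall} pointed out that it was not even known whether the block $11$
occurs infinitely often. That was established in 2026 by Campbell
\cite{campbell}, through a refinement of the construction of Erd\H{o}s. These
constructions work at very sparse positions, so they carry no information on
frequencies.

The mechanism behind Theorem~\ref{thm:intro} is easy to describe. One has
$E=\sum\tau(n)2^{-n}$, where $\tau$ counts divisors, and $\tau(n)$ is usually a
small integer times a power of $2$ whose exponent is close to $\log\log n$. The
$n$-th term therefore deposits a small integer some distance to the left of the
$n$-th place. This distance fluctuates by about $\sqrt{\log\log n}$, and we
shall prove that the deposits form in the limit a marked Poisson process. Their
sum, once the carries are made, is not uniformly distributed.

Coincidences between the values of $n+\omega(n)$, where $\omega$ counts prime
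factors, were studied by Erd\H{o}s, Pomerance and S\'ark\"ozy \cite{eps}. Khan
\cite{khan} proved a Poisson law for the integers at which $\omega$ falls into
a range of growing width. Our problem involves the \emph{exact} number of prime
factors of \emph{unboundedly many} consecutive integers. It is not covered by
the recent theorems on two-point correlations of multiplicative functions
\cite{taoteravainen,openai}, and we do not use them.

We do borrow several ideas. The prime factors of moderate size are handled by
the model of Kubilius \cite{kubilius}. Many dilated copies of the problem are
examined at once, as in Tao's entropy decrement argument \cite{tao} and in the
proof by Tao and Ter\"av\"ainen \cite{taoteravainen} that $\sum\omega(n)2^{-n}$
is irrational. The dilations are chosen by the reasoning of Erd\H{o}s on the
multiplication table \cite{erdos60}, and their near orthogonality is in the
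spirit of Daboussi and K\'atai \cite{katai}. The deepest input is an
exponential sum estimate of Matom\"aki, Radziwi{\l}{\l} and Tao \cite{mrt},
which rests on \cite{mr}.

After two preliminary sections, the paper has two parts. Part~1 states the
Poisson law, constructs the limit measures and derives all the results on
digits. Part~2 proves the Poisson law.

\tableofcontents

\section{Notation and preliminaries}

The letter $p$ denotes a prime. We put $\ee(y)=e^{2\pi\ii y}$, and $\|y\|$ is
the distance from $y$ to $\ZZ$. The interval $[0,1)$ is identified with
$\RR/\ZZ$, and $\Leb$ is its Lebesgue measure. For an integer $n\neq0$,
$\odd(n)$ is $n$ divided by the largest power of $2$ dividing it, and
$\odd(0)=0$. A real number $y$ is \emph{normal in base $2$} if
$(2^my)_{m\geq1}$ is equidistributed modulo $1$. It is \emph{simply normal} in
that base if each of the digits $0$ and $1$ has frequency $\frac12$.

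An integer $a_0\geq2$ is fixed throughout. Let $f(n)$ be the number of primes
$p>a_0$ which divide $n$ exactly once. This is an additive function. The
\emph{core} $n^\flat$ of $n$ is the quotient of $n$ by the product of these
$f(n)$ primes, and $\cR$ is the set of all cores. We have
\begin{equation}\label{eq:cores}
  \sum_{r\in\cR}\frac{\tau(r)}r
  =\prod_{p\leq a_0}\Bigl(1-\frac1p\Bigr)^{-2}
   \prod_{p>a_0}\Bigl(1+\frac3{p^2}+\frac4{p^3}+\cdots\Bigr)<\infty .
\end{equation}
The integers with core $r$ are the products of $r$ with the squarefree integers
prime to $r$ and to $a_0!$. They have a density $\varpi(r)$, and at most $y/r$
of them are $\leq y$. By dominated convergence, $\varpi$ is a probability on
$\cR$. It is the law of the core of the formal product $\prod_pp^{v_p}$, where
the $v_p$ are independent and $\PP(v_p=v)=(1-p^{-1})p^{-v}$ for $v\geq0$.

For $F\in\ell^2(\ZZ)$, the Fourier transform is normalized by
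$F(u)=\int_0^1\widehat F(\alpha)\ee(\alpha u)\,\rd\alpha$. The fundamental lemma
of the sieve, the Tur\'an--Kubilius inequality and the Sathe--Selberg theorem
are used in their textbook forms \cite{tenenbaum}.

\section{Bounded perturbations and predictable sets}

We isolate here an elementary probabilistic fact. A sequence of independent
variables rarely falls into small sets which are determined by its past. This
remains true after a bounded perturbation, even if the perturbation is chosen
with full knowledge of the sequence. In Part~2 the perturbation will come from
the prime factors over which we have no control.

\begin{prop}\label{prop:hit}
  Let $Y_1,\dots,Y_n$ be independent integer-valued random variables, and $\cZ$
  a set of $q$ integers. Let $0<\ve,\beta<1$ be such that
  $\eta=2q\beta^\ve\leq\frac12$. For each $i$ and each
  $(y_1,\dots,y_{i-1})\in\ZZ^{i-1}$, let $\cB_i(y_1,\dots,y_{i-1})\subset\ZZ$
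  satisfy
  \begin{equation}
    \PP\bigl(Y_i+z\in\cB_i(y_1,\dots,y_{i-1})\bigr)\leq\beta\qquad(z\in\cZ).
  \end{equation}
  Let $\Delta_1\geq\dots\geq\Delta_n\geq0$. Then, with probability at least
  $1-2\eta$, all the sequences $(X_i)$ with $X_i-Y_i\in\cZ$ for every $i$
  satisfy simultaneously
  \begin{equation}\label{eq:hit}
    \sum_{i\,:\,X_i\in\cB_i(X_1,\dots,X_{i-1})}\Delta_i\leq\ve\sum_{i=1}^n\Delta_i .
  \end{equation}
\end{prop}
\begin{proof}
  Call $i$ a \emph{hit} if it contributes to the left-hand side. Fix $k\leq n$
  and $z_1,\dots,z_k\in\cZ$, and take $X_i=Y_i+z_i$. By successive
  conditioning, a given set $J\subset\{1,\dots,k\}$ consists of hits with
  probability at most $\beta^{\#J}$. So the probability that some choice of
  $z_1,\dots,z_k$ produces more than $\ve k$ hits among the first $k$ indices
  is at most $q^k2^k\beta^{\ve k}=\eta^k$. Outside an event of probability
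  $\sum_{k\geq1}\eta^k\leq2\eta$, Equation~\eqref{eq:hit} therefore holds
  whenever $(\Delta_i)$ is the indicator function of an initial segment. Every
  non-increasing non-negative sequence is a non-negative combination of such
  functions.
\end{proof}

\part{Stochastic radix expansions and the digits of Kempner sums}

\section{Displaced terms and the Poisson law}

Let $u_1,\dots,u_{a_0}$ be integers, not all zero, and let $u_a=0$ for $a>a_0$.
Expanding each term of Equation~\eqref{eq:Ea} in a geometric series, we obtain
\begin{equation}\label{eq:S}
  S=\sum_{a\leq a_0}u_aE_a=\sum_{n\geq1}\frac{g(n)}{2^n},
  \qquad g(n)=\sum_{a\mid n}u_a\,\tau(n/a).
\end{equation}
An integer $a\leq a_0$ divides $n$ if and only if it divides $n^\flat$, and then
$\tau(n/a)=\tau(n^\flat/a)2^{f(n)}$. Hence
\begin{equation}\label{eq:displaced}
  S=\sum_{n\geq1}g(n^\flat)\,2^{-(n-f(n))},\qquad g(r)=O(\tau(r)).
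\end{equation}
So $n$ deposits the amount $g(n^\flat)$ at the place $n-f(n)$. The next theorem
says that these places, seen from a random $m\leq x$, form in the limit a
Poisson process on $\ZZ$ of intensity $1$, and that the cores are independent
marks with law $\varpi$.

\begin{theo}[Poisson law for the displaced terms]\label{thm:poisson}
  Let $\psi:\ZZ\times\cR\to\CC$ have finite support and satisfy
  $|1+\psi|\leq1$. Then
  \begin{equation}\label{eq:poisson}
    \lim_{x\to\infty}\frac1x\sum_{1\leq m\leq x}\,\prod_{n\geq1}
    \Bigl(1+\psi\bigl(n-f(n)-m,\,n^\flat\bigr)\Bigr)
    =\exp\Bigl(\sum_{j\in\ZZ}\sum_{r\in\cR}\varpi(r)\psi(j,r)\Bigr).
  \end{equation}
\end{theo}

Part~2 contains the proof, and does not depend on the remainder of Part~1.

\section{Compound Poisson digits and a singular measure}

Let $\mathbf r$ be a random core with law $\varpi$, and let
$\mathbf c=\odd(g(\mathbf r))$. By Equation~\eqref{eq:cores},
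$\EE|\mathbf c|<\infty$. Let $A_1,A_2,\dots$ be independent random integers,
each of which is the sum of a Poisson number, with mean $1$, of independent
copies of $\mathbf c$. Thus
\begin{equation}\label{eq:Achar}
  \EE\,\ee(yA_j)=\exp\bigl(\EE\,\ee(y\mathbf c)-1\bigr)\qquad(y\in\RR).
\end{equation}
The radix expansion $\sum_{j\geq1}A_j2^{-j}$ converges absolutely almost surely.
Let $\nu_S$ be its law modulo $1$. By independence,
\begin{equation}\label{eq:nuhat}
  \int_0^1\ee(hy)\,\rd\nu_S(y)
  =\exp\Bigl(\sum_{j\geq1}\EE\bigl(\ee(h\mathbf c2^{-j})-1\bigr)\Bigr)
  \qquad(h\in\ZZ).
\end{equation}
The series in the exponent converges absolutely, so none of these Fourier
coefficients is zero.

\begin{prop}\label{prop:nu}
  The measure $\nu_S$ is invariant and ergodic under $y\mapsto2y\bmod1$. It is
  singular, it gives positive mass to every non-empty open interval, and it has
  no atoms.
\end{prop}
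\begin{proof}
  Shifting the sequence $(A_j)$ doubles its sum modulo $1$. So $\nu_S$ is a
  factor of a Bernoulli shift, and it is invariant and ergodic. By
  Equation~\eqref{eq:nuhat} it differs from $\Leb$, and distinct ergodic
  invariant probabilities are mutually singular.

  Let $a$ be the least index with $u_a\neq0$. Then $a\in\cR$ and $g(a)=u_a$, so
  $\mathbf c$ takes the odd value $c_0=\odd(u_a)$ with positive probability.
  Given a dyadic point $v2^{-k}$ with $k\geq1$, choose $n\geq0$ with
  $nc_0\equiv v\pmod{2^k}$, and take any $K\geq k$. With positive probability,
  $A_k=nc_0$ and $A_j=0$ for the other $j\leq K$. Independently, with
  probability at least $\frac12$, the terms $j>K$ contribute at most
  $2^{1-K}\EE|\mathbf c|$ in absolute value. Hence the support contains all
  dyadic points, and is the whole circle.

  Finally, an ergodic invariant probability with an atom is carried by a
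  periodic orbit, which is incompatible with full support.
\end{proof}

\section{Main Theorem: the block frequencies}\label{sec:main}

\begin{theo}[The digit law of binary Kempner--Irwin sums]\label{thm:main}
  Let $S$ be as in Equation~\eqref{eq:S}. The sequence $(2^mS)_{m\geq1}$ is
  distributed modulo $1$ according to $\nu_S$. Each non-empty binary word $w$
  occurs in the expansion of the fractional part of $S$ with limiting frequency
  $\nu_S(\Cyl_w)>0$. No element of the $\QQ$-vector space spanned by
  $1,E_1,E_2,\dots$ is normal in base $2$.
\end{theo}
\begin{proof}
  Fix $h\in\ZZ$ and put $\psi(j,r)=\ee(hg(r)2^{-j})-1$. This vanishes for
  $j\leq0$ and is $O(\tau(r)2^{-j})$. By Equation~\eqref{eq:displaced},
  \begin{equation}\label{eq:product}
    \ee(h2^mS)=\prod_{n\geq1}\Bigl(1+\psi\bigl(n-f(n)-m,\,n^\flat\bigr)\Bigr).
  \end{equation}
  Let $\psi_K$ be equal to $\psi$ where $\max(j,r)\leq K$, and to zero
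  elsewhere. All factors have modulus $1$, so replacing $\psi$ by $\psi_K$
  changes the product by at most the sum over $n$ of $|\psi-\psi_K|$. We add
  these errors over $m\leq x$. The integers $n>2x$ contribute
  $O(\sum_{m\leq x}\sum_{n>2x}\tau(n)2^{m-n})=O(1)$. The others contribute at
  most
  \begin{equation}
    \sum_{j\geq1}\sum_{r\in\cR}\frac{2x}r\,\bigl|\psi(j,r)-\psi_K(j,r)\bigr| .
  \end{equation}
  By Equation~\eqref{eq:cores}, this is $x$ times a quantity which tends to
  zero as $K\to\infty$. We apply Theorem~\ref{thm:poisson} to $\psi_K$ and then
  let $K\to\infty$:
  \begin{equation}
    \lim_{x\to\infty}\frac1x\sum_{m\leq x}\ee(h2^mS)
    =\exp\Bigl(\EE\sum_{j\geq1}\bigl(\ee(hg(\mathbf r)2^{-j})-1\bigr)\Bigr).
  \end{equation}
  The inner sum does not change when $g(\mathbf r)$ is replaced by its odd
  part. The limit is therefore given by Equation~\eqref{eq:nuhat}, and Weyl's
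  criterion proves the first claim. The second follows from
  Proposition~\ref{prop:nu}.

  By Weyl's criterion again, a non-zero integer multiple of a normal number is
  normal. Each element of the span has such a multiple which is either an
  integer, or an integer plus some $S$ (for a suitable $a_0$). Since
  $\nu_S\neq\Leb$, the last claim follows.
\end{proof}

\section{The carry and the excess of zeros}

We now take $S=E$ and write $\nu=\nu_E$. Here $g=\tau$, so
\begin{equation}
  \mathbf c=\prod_p\mathbf c_p,\qquad \mathbf c_p=\odd(v_p+1),
  \qquad \PP(v_p+1=j)=\frac{p-1}{p^j}\quad(j\geq1),
\end{equation}
with independent factors, and $\gamma_c=\PP(\mathbf c=c)$. Let $\chi$ be the
non-principal character modulo $4$, and $\theta=\EE\chi(\mathbf c)$. The numbers
$\gamma_1$, $\theta$ and $\EE\mathbf c$ are Euler products, and
$\gamma_3/\gamma_1$ is the sum over $p$ of
$\PP(\mathbf c_p=3)/\PP(\mathbf c_p=1)$. Their local terms are as follows, each
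within $2\cdot10^{-4}$.

\begin{center}\footnotesize
\begin{tabular}{c|ccccccc}
  $p$&$2$&$3$&$5$&$7$&$11$&$13$&$\geq17$\\\hline
  $\PP(\mathbf c_p=1)$&0.8164&0.9139&0.9664&0.9821&0.9924&0.9945&0.9841\\
  $\PP(\mathbf c_p=3)/\PP(\mathbf c_p=1)$
    &0.1725&0.0841&0.0334&0.0179&0.0076&0.0055&0.0160\\
  $\EE\chi(\mathbf c_p)$&0.7015&0.8445&0.9354&0.9649&0.9850&0.9891&0.9686\\
  $\EE\mathbf c_p$&1.4805&1.1931&1.0700&1.0366&1.0153&1.0111&1.0325
\end{tabular}
\end{center}

The last column is a sum in the second row and a product in the other rows. It
is obtained from $\sum_{p\geq17}(p-1)p^{-3}=0.01594\ldots$, which follows from
$\sum_pp^{-2}=0.452247\ldots$ and $\sum_pp^{-3}=0.174762\ldots$, and from
$\sum_{p\geq17}p^{-4}<3\cdot10^{-5}$. We shall need only the bounds
\begin{equation}\label{eq:num}
  0.68<\gamma_1<0.69,\qquad\gamma_3>0.23,\qquad0.50<\theta<0.51,
  \qquad\EE\mathbf c<2.1 .
\end{equation}

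\begin{prop}\label{prop:bias}
  There holds $\nu(\Cyl_0)>\frac12$.
\end{prop}
\begin{proof}
  Define the \emph{carries} $C_j=\lfloor\sum_{k\geq1}A_{j+k}2^{-k}\rfloor$, and
  let $\delta$ be the first binary digit of the fractional part of
  $\sum_kA_k2^{-k}$. Then
  \begin{equation}\label{eq:carry}
    A_1+C_1=2C_0+\delta .
  \end{equation}
  The variable $C_1$ is independent of $A_1$, has finite mean, and has the same
  law as $C_0$. Put $\pi_k=\PP(C_0=k)$ and $\pi_*=\PP(C_0\geq6)$.

  The values $0$, $1$, $2$, $3$ of $A_1$ have probabilities $e^{-1}$ times $1$,
  $\gamma_1$, $\gamma_1^2/2$ and $\gamma_1^3/6+\gamma_3$. Computing $\pi_0$ and
  $\pi_1$ from Equation~\eqref{eq:carry} gives
  \begin{align}
    e\pi_0&=(1+\gamma_1)\pi_0+\pi_1,\\
    e\pi_1&=\Bigl(\frac{\gamma_1^2}2+\frac{\gamma_1^3}6+\gamma_3\Bigr)\pi_0
      +\Bigl(\gamma_1+\frac{\gamma_1^2}2\Bigr)\pi_1+(1+\gamma_1)\pi_2+\pi_3 .
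  \end{align}
  With Equation~\eqref{eq:num} we deduce
  \begin{equation}\label{eq:lp1}
    1.028\,\pi_0\leq\pi_1\leq1.039\,\pi_0,\qquad 1.68\,\pi_2+\pi_3\leq1.37\,\pi_0 .
  \end{equation}

  Suppose, for a contradiction, that $\PP(\delta=1)\geq\frac12$. Taking means
  in Equation~\eqref{eq:carry} gives $\EE C_0=\EE\mathbf c-\EE\delta<1.6$, so
  \begin{equation}\label{eq:lp2}
    0.4\,\pi_2+1.4\,\pi_3+4.4\,\pi_*<1.6\,\pi_0+0.6\,\pi_1\leq2.23\,\pi_0 .
  \end{equation}
  In particular $\pi_0>0$. We multiply the last inequality of
  Equation~\eqref{eq:lp1} by $0.55$, multiply Equation~\eqref{eq:lp2} by
  $0.23$, and add:
  \begin{equation}\label{eq:lp3}
    \pi_2+0.3\,\pi_3+\pi_*\leq1.27\,\pi_0 .
  \end{equation}

  As $\mathbf c$ is odd, Equation~\eqref{eq:Achar} gives
  $\EE(-1)^{A_1}=e^{-2}$ and $\EE\,\ii^{A_1}=e^{\ii\theta-1}$. Put
  $\varphi=\frac\pi4-\theta$ and $t=\tan\varphi$, so that $0.28<t<0.3$. From
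  Equation~\eqref{eq:carry} and the identity
  $(-1)^{\lfloor n/2\rfloor}=\re((1-\ii)\ii^n)$,
  \begin{equation}
    \begin{split}
      \EE(-1)^{C_0}&=\frac{\sqrt2}e\re\bigl(e^{-\ii\varphi}\,\EE\,\ii^{C_1}\bigr)\\
      &\geq\frac{\sqrt2\cos\varphi}e\bigl(\pi_0+t\pi_1-\pi_2-t\pi_3-\pi_*\bigr).
    \end{split}
  \end{equation}
  Since $\pi_0+t\pi_1\geq1.28\,\pi_0$, this is positive by
  Equation~\eqref{eq:lp3}. But then
  $\EE(-1)^\delta=e^{-2}\,\EE(-1)^{C_1}>0$, against our assumption.
\end{proof}

Theorem~\ref{thm:main} and Propositions~\ref{prop:nu} and \ref{prop:bias}
together give Theorem~\ref{thm:intro}.

\begin{rema}
  It is conjectured that irrational algebraic numbers are normal. By
  Theorem~\ref{thm:intro}, their simple normality in base $2$ would already
  imply that $E$ is transcendental.
\end{rema}

\part{Overlapping dilations and the proof of the Poisson law}

\section{Outline and parameters}

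On a short interval, $f$ is a sequence of independent Poisson variables plus a
small perturbation, which is due mainly to the large primes. Nothing useful is
known about this perturbation, and a priori it could move each point $n-f(n)$ by
a few places so as to create almost any local pattern. However, $f$ is
additive. We embed many intervals into a single one, by dilating them by
different factors $d$ of the same size, in such a way that a typical integer is
shared by a great number of them. It carries the same perturbation in all of
them. The perturbation then has too few possible values to affect most of these
intervals at once, and Proposition~\ref{prop:hit} makes this precise. Periodic
patterns escape the argument, and are treated with \cite{mrt}.

We fix $\psi$ as in Theorem~\ref{thm:poisson}, and $j_0$ such that
$\psi(j,r)=0$ for $|j|>j_0$. Put
\begin{equation}
  \Psi(r)=\sum_j\psi(j,r),\qquad\Psi_0=\sum_r\varpi(r)\Psi(r).
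\end{equation}
Note that $\re\Psi(r)\leq0$. We also fix $0<\ve<1$, and set $C=4+8/\ve$. Unless
otherwise stated, implied constants depend on $a_0$ and $\psi$ only. The integer
$x$ tends to infinity, and the rate of decay in $o(\cdot)$ may depend on $\ve$.
\emph{With high probability} means with probability $1-o(1)$.

The parameters are
\begin{gather}
  \lambda=\log\log x,\quad\ell=\log\lambda,\quad
  D=\lfloor e^{\ell^{1/4}}\rfloor,\quad Q=e^{\ell^{1/3}},\quad W=e^{\ell^{1/2}},\\
  U=\lfloor\lambda^{1/4}\rfloor,\qquad M=\lceil\ell\sqrt\lambda\,\rceil,\qquad L=DM .
\end{gather}
In the list $\ell,D,Q,W,\lambda$, each term eventually exceeds any fixed power
of the preceding one. In particular $L=\lambda^{1/2+o(1)}$.

An integer is \emph{smooth} if all its prime factors are $\leq2D$, and
\emph{rough} if none is. Each $n$ is the product of its smooth part and its
rough part. The letters $s$ and $t$ denote smooth integers. Let
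\begin{equation}
  \kappa=\prod_{p\leq2D}\Bigl(1-\frac1p\Bigr)\asymp\ell^{-1/4},
  \qquad\text{so that}\qquad\sum_s\frac\kappa s=1 .
\end{equation}
By the fundamental lemma of the sieve, uniformly for $s\leq Q$ and for intervals
$J$ of length $|J|\geq\lambda^{1/5}$,
\begin{equation}\label{eq:sieve}
  \#\{n\in J:\ n\text{ has smooth part }s\}=(1+o(1))\frac\kappa s|J| .
\end{equation}

\section{A random interval and its Poisson model}

Let $N$ be uniformly distributed on $\{1,\dots,2Dx\}$. For $1\leq i\leq L$, let
$X_i$ be the value of $f$ at the rough part of $N+i$. Define
\begin{equation}
  \Pi=\prod_{p\leq2D}p^{\lceil\ell\rceil}=x^{o(1)},\qquad
  \rho=\bigl(\lceil N/x\rceil,\ N\bmod\Pi\bigr),
\end{equation}
and
\begin{equation}
  P=\lambda^3,\qquad z=x^{1/\lambda^3},\qquad
  \mu=\sum_{P<p\leq z}\frac1p=\lambda+O(\ell).
\end{equation}

\begin{prop}\label{prop:model}
  On an extension of the probability space there are independent Poisson
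  variables $Y_1,\dots,Y_L$ of mean $\mu$, jointly independent of $\rho$, such
  that with high probability
  \begin{equation}\label{eq:XY}
    0\leq X_i-Y_i\leq\ell^2\qquad(1\leq i\leq L).
  \end{equation}
\end{prop}
\begin{proof}
  Condition on $\rho$. Then $N$ is uniform on a progression with difference
  $\Pi$ and at least $\sqrt x$ terms. A prime $p\in(P,z]$ does not divide
  $\Pi$, and it divides at most one $N+i$. Let $\iota_p$ be that index $i$, or
  $0$ if there is none. We compare $(\iota_p)$ with independent variables
  $\iota_p^*\in\{0,\dots,L\}$ which take each non-zero value with probability
  $1/p$. If non-zero values are prescribed on a set $\cP$ of primes, the
  probability is $\prod_{p\in\cP}p^{-1}$ for $\iota^*$. It is the same for
  $\iota$, up to $O(x^{-1/2})$.

  Let $k=\lceil\lambda^2\rceil$, so that $L\mu=o(k)$ and $(2Lz)^k=x^{o(1)}$. Let
  $\sigma$ be a configuration whose support $\cP$ has at most $k$ elements. We
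  express the vanishing outside $\cP$ by inclusion--exclusion, stopped at order
  $k$. The Bonferroni inequalities give
  \begin{equation}
    \bigl|\PP(\iota=\sigma\mid\rho)-\PP(\iota^*=\sigma)\bigr|
    \leq2\frac{(L\mu)^k}{k!}\prod_{p\in\cP}\frac1p+O\bigl((2Lz)^kx^{-1/2}\bigr).
  \end{equation}
  There are at most $(2Lz)^k$ such configurations, so these errors add up to at
  most $2e^{L\mu}(L\mu)^k/k!+x^{-1/2+o(1)}=o(1)$. The support of $\iota^*$ has
  mean size $L\mu$, so it has at most $k$ elements with high probability. Hence
  the laws of $\iota$ and $\iota^*$ are at total variation distance $o(1)$,
  uniformly in $\rho$.

  Replacing the vector $(\Un_{\iota_p^*=i})_{1\leq i\leq L}$ by independent
  Poisson variables of mean $1/p$ costs at most $(L/p)^2$ in total variation,
  and $\sum_{p>P}(L/p)^2=o(1)$. We may therefore couple, for each value of
  $\rho$, so that with high probability every $Y_i$ is the number of primes of
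  $(P,z]$ dividing $N+i$.

  The probability that some $N+i$ is divisible by the square of a prime $p>P$
  is $O(L/P)$. It remains to bound the number $\omega'(N+i)$ of prime factors
  outside $(P,z]$. We have
  \begin{equation}
    \sum_{n\leq3Dx}2^{\omega'(n)}
    \leq3Dx\prod_{\substack{p\leq3Dx\\p\notin(P,z]}}\Bigl(1+\frac1p\Bigr)
    =O(Dx\,\ell\lambda^3).
  \end{equation}
  So some $\omega'(N+i)$ exceeds $\ell^2$ with probability
  $O(L\ell\lambda^32^{-\ell^2})=o(1)$.
\end{proof}

We shall use repeatedly that $\PP(Y_i=y)\leq\lambda^{-1/2}$ for every integer
$y$, which follows from Stirling's formula.

\section{Dilations with many common multiples}

For a set $\cD$ of integers in $(D,2D]$, let $\Delta(t)$ be the number of
elements of $\cD$ dividing $t$. A smooth integer $t$ is \emph{admissible} if
\begin{equation}
  t\leq DQ\qquad\text{and}\qquad\Delta(t)\geq\ell^C .
\end{equation}
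A pair $(d,s)$, with $d\in\cD$ and $s$ smooth, is \emph{admissible} if $ds$ is.
The quotients of $ds$ by its divisors in $\cD$ are distinct positive integers
less than $2s$. So an admissible pair satisfies
\begin{equation}\label{eq:srange}
  \tfrac12\ell^C<s<Q .
\end{equation}
Let $\eta_d$ be the sum of $\kappa/s$ over the $s$ for which $(d,s)$ is not
admissible.

\begin{prop}\label{prop:dilations}
  One can choose a non-empty $\cD$ such that $\sum_{d\in\cD}\eta_d=o(\#\cD)$.
\end{prop}
\begin{proof}
  In this proof the constants may depend on $C$. Put $\Lambda=\log\log D$,
  $\beta=e^{10C}$, $\beta'=\beta+\frac12$ and $\phi(y)=y\log y-y+1$. We take
  \begin{equation}
    \cD=\{d\in(D,2D]:\ \omega(d)=\lfloor\beta\Lambda\rfloor\}.
  \end{equation}
  By the Sathe--Selberg theorem, if $k\sim\beta\log\log y$, the number of
  $n\leq y$ with $\omega(n)=k$ is asymptotic to a positive constant times
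  $y(\log\log y)^{k-1}/((k-1)!\log y)$. We apply this with $y=D$ and $y=2D$, and
  use Stirling's formula:
  \begin{equation}\label{eq:Dsize}
    \#\cD=D(\log D)^{-\phi(\beta)+o(1)} .
  \end{equation}

  Fix $d\in\cD$, and let $s$ be random with law $\kappa/s$. The mean of
  $\log s$ is $O(\log D)=o(\log Q)$, so $ds\leq DQ$ with high probability. The
  events $p\mid s$, for $p\leq2D$, are independent with probabilities $1/p$,
  and $\sum_{p\mid d}1/p=O(\log\Lambda)$. The number of primes dividing $s$ but
  not $d$ thus has mean $(1+o(1))\Lambda$ and variance $O(\Lambda)$. So
  $\omega(ds)\geq\beta'\Lambda$ with high probability, uniformly in $d$.

  The remaining non-admissible pairs have $\omega(ds)\geq\beta'\Lambda$ and
  $\Delta(ds)<\ell^C$. We group them by $t=ds$, and use $1/s\leq2D/t$. Their
  total mass is at most
  \begin{equation}
    \begin{split}
      2D\ell^C\sum_t\frac\kappa t(\beta')^{\omega(t)-\beta'\Lambda}
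      &=2D\ell^C(\beta')^{-\beta'\Lambda}\prod_{p\leq2D}\Bigl(1+\frac{\beta'-1}p\Bigr)\\
      &=O\bigl(D(\log D)^{4C-\phi(\beta')}\bigr).
    \end{split}
  \end{equation}
  Since $\phi(\beta')-\phi(\beta)\geq\frac12\log\beta=5C$, this is $o(\#\cD)$ by
  Equation~\eqref{eq:Dsize}.
\end{proof}

We keep this set $\cD$, and put $T=M\,\#\cD$. We note that
\begin{equation}\label{eq:sumt}
  \sum_t\Delta(t)\frac Lt=\sum_{d\in\cD}\frac Ld\sum_s\frac1s\leq\frac T\kappa
  =O(\ell^{1/4}T).
\end{equation}

Fix a total order $\prec$ on the admissible integers along which $\Delta$ is
non-increasing. An index $i\in\{1,\dots,L\}$ is a \emph{site} if the smooth part
$t_i$ of $N+i$ is admissible. Its \emph{weight} is $\Delta_i=\Delta(t_i)$. We
list the sites according to $\prec$ on the $t_i$, and by increasing $i$ in case
of equality. Their total weight is
\begin{equation}\label{eq:weight}
  \sum_i\Delta_i\leq\sum_{d\in\cD}\Bigl(\frac Ld+1\Bigr)\leq2T .
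\end{equation}
All exponents in an admissible $t$ are less than $\ell$. So $N+i$ has smooth
part $t$ if and only if $\gcd(N+i,\Pi)=t$. The sites, their weights and their
order therefore depend only on $\rho$.

\section{Windows, batches and a telescoping sum}

We center the displaced points, by setting
\begin{equation}
  \xi(n)=n-f(n)+\lfloor\mu\rfloor,\qquad
  \Phi(m)=\prod_{n\geq1}\bigl(1+\psi(\xi(n)-m,n^\flat)\bigr).
\end{equation}
The mean of $\Phi$ over $1\leq m\leq x$ differs by $o(1)$ from the mean in
Equation~\eqref{eq:poisson}. For $d\in\cD$, define the \emph{window}
\begin{equation}
  V_d=\begin{cases}\{n:\ N<dn\leq N+L\}&\text{if }N\leq dx,\\
    \emptyset&\text{if }N>dx.\end{cases}
\end{equation}
It is contained in $[1,x+L]$ and has at most $M+1$ elements. An integer belongs
to $V_d$ with probability at most $M/(2x)$, and with exactly this probability if
it lies in $(L,x]$. Hence the random variable
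\begin{equation}
  \Sigma_0=\sum_{d\in\cD}\sum_{m\in V_d}\bigl(\Phi(m)-e^{\Psi_0}\bigr)
\end{equation}
satisfies
\begin{equation}\label{eq:reduction}
  \EE\Sigma_0=\frac T2\Bigl(\frac1x\sum_{m\leq x}\Phi(m)-e^{\Psi_0}+o(1)\Bigr).
\end{equation}
As $\Sigma_0=O(T)$ always, it is enough to show that $\Sigma_0=O(\sqrt\ve\,T)$
with high probability.

For an admissible pair $(d,s)$, the \emph{batch} $B_{d,s}$ is the set of
$n\in V_d$ with smooth part $s$. For such an $n$, the index $i=dn-N$ is a site
with $t_i=ds$, and
\begin{equation}\label{eq:xiX}
  \xi(n)=n+\lfloor\mu\rfloor-f(s)-X_i .
\end{equation}
When Equation~\eqref{eq:XY} holds, we thus have
\begin{equation}\label{eq:xistar}
  \xi(n)=\xi^*(n)+O(\ell^2),\qquad\xi^*(n)=n+\lfloor\mu\rfloor-Y_{dn-N}.
\end{equation}
Whenever we condition on $\rho$, the positions attached to the window $V_d$ are
measured from the origin $\lfloor N/d\rfloor$. Since $d\mid\Pi$, the windows, the
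batches and the maps $n\mapsto dn-N$ then become deterministic.

From now on, sums and products over $s$ are restricted to admissible pairs
$(d,s)$. Define
\begin{equation}
  \Phi_{d,s}(m)=\prod_{n\in B_{d,s}}\bigl(1+\psi(\xi(n)-m,s^\flat)\bigr),\qquad
  \Theta_s=\exp\Bigl(\frac\kappa s\Psi(s^\flat)\Bigr).
\end{equation}
Both have modulus at most $1$. We are going to replace each $\Phi_{d,s}$ by
$\Theta_s$, one batch at a time. This leads to the functions
\begin{gather}
  G_{d,s}(m)=\prod_{ds'\prec ds}\Phi_{d,s'}(m)\prod_{ds'\succ ds}\Theta_{s'},
  \label{eq:G}\\
  F_{d,s}(u)=\sum_{m\in V_d}G_{d,s}(m)\,\psi(u-m,s^\flat)\qquad(u\in\ZZ).
  \label{eq:F}
\end{gather}
The function $F_{d,s}$ is $O(1)$, and it vanishes at distance more than $j_0$
from $V_d$. It is identically zero if $V_d$ is empty. It involves only the
batches which precede $B_{d,s}$.

\begin{prop}\label{prop:telescope}
  With high probability, $\Sigma_0=\Sigma_1+o(T)$, where
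  \begin{equation}
    \Sigma_1=\sum_{d,s}\Bigl(\sum_{n\in B_{d,s}}F_{d,s}(\xi(n))
      -\frac\kappa s\sum_{u\in\ZZ}F_{d,s}(u)\Bigr).
  \end{equation}
\end{prop}
\begin{proof}
  Call $n\leq2x$ \emph{irregular} if $|\xi(n)-n|>\sqrt{\ell\lambda}$, or if
  $p^2\mid n$ for some $p>2D$. By the Tur\'an--Kubilius inequality there are
  $o(x)$ irregular integers. Any other $n\leq 2x$ has the same core as its
  smooth part, and the integers $n>2x$ do not affect $\Phi$ on the windows. For
  $m\in V_d$, we therefore have $\Phi(m)=\prod_s\Phi_{d,s}(m)$ except in three
  cases.
  \begin{itemize}
  \item The integer $m$ is within $j_0$ of $\xi(n)$ for an irregular $n$. There
    are $o(x)$ such $m$, so the expected number of them in $V_d$ is $o(M)$.
  \item The integer $m$ is within $\sqrt{\ell\lambda}+j_0$ of an end of $V_d$.
    This concerns $o(M)$ values.
  \item The integer $m$ is within $j_0$ of $\xi(n)$ for some $n\in V_d$ lying in
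    no batch. By Equation~\eqref{eq:sieve}, this concerns $O(\eta_dM)+o(M)$
    values.
  \end{itemize}
  Next, the sum of $\kappa/s$ over all smooth $s$ with a given core $r$ is
  $\varpi(r)+O(1/D)$. So $\prod_s\Theta_s=e^{\Psi_0}+O(\eta_d)+o(1)$. By
  Proposition~\ref{prop:dilations} and Markov's inequality, with high
  probability
  \begin{equation}\label{eq:tele}
    \begin{split}
      \Sigma_0+o(T)&=\sum_d\sum_{m\in V_d}
        \Bigl(\prod_s\Phi_{d,s}(m)-\prod_s\Theta_s\Bigr)\\
      &=\sum_{d,s}\sum_{m\in V_d}G_{d,s}(m)\bigl(\Phi_{d,s}(m)-\Theta_s\bigr).
    \end{split}
  \end{equation}

  We now replace $\Theta_s$ by $1+\kappa\Psi(s^\flat)/s$, and $\Phi_{d,s}(m)$ by
  $1+\sum_{n\in B_{d,s}}\psi(\xi(n)-m,s^\flat)$. This turns the last line of
  Equation~\eqref{eq:tele} into $\Sigma_1$. The first replacement costs
  $O(M/s^2)$ for each pair $(d,s)$. The second costs $O(k(k-1))$ at a point $m$
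  where $k$ terms of the sum are non-zero. Under Equation~\eqref{eq:xistar}, its
  cost for the pair $(d,s)$ is thus at most a constant times the number of
  pairs $n\neq n'$ in $B_{d,s}$ with $\xi^*(n)-\xi^*(n')=O(\ell^2)$. The $Y_i$
  being independent, that number has expectation
  \begin{equation}
    O\Bigl(\frac{M^2}{s^2}\cdot\frac{\ell^2}{\sqrt\lambda}\Bigr)
    =O\Bigl(\frac{M\ell^3}{s^2}\Bigr).
  \end{equation}
  By Equation~\eqref{eq:srange}, the sum over all $(d,s)$ is
  $O(T\ell^{3-C})=o(T)$. Markov's inequality completes the proof.
\end{proof}

\section{Equidistribution at a coarse scale}

The perturbation is invisible at the scale $U$. We introduce the averaging
operator
\begin{equation}
  (\sA F)(u)=\frac1U\sum_{k=1}^UF(u+k),\qquad
  \widehat{\sA F}=K\widehat F,\qquad K(\alpha)=\frac1U\sum_{k=1}^U\ee(k\alpha).
\end{equation}
For any function $F$ on $\ZZ$,
\begin{equation}\label{eq:sigma}
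  \begin{gathered}
    \sum_{n\in B_{d,s}}(\sA F)(\xi(n))=\sum_uF(u)\sigma_{d,s}(u),\\
    \sigma_{d,s}(u)=\frac1U\#\{n\in B_{d,s}:\ u-U\leq\xi(n)<u\}.
  \end{gathered}
\end{equation}

\begin{prop}\label{prop:coarse}
  With high probability, uniformly over the admissible pairs,
  $\sigma_{d,s}(u)\leq2\kappa/s$ for every $u\in\ZZ$, and
  $\sigma_{d,s}(u)=(1+o(1))\kappa/s$ for every $u\in V_d$ at distance at least
  $\sqrt{\ell\lambda}$ from the ends of $V_d$.
\end{prop}
\begin{proof}
  Condition on $\rho$, and assume that $V_d$ is not empty. Let $J$ be an
  interval of integers with $U/2\leq|J|\leq2U$, and put $v=\kappa|J|/s$, so that
  $v\geq\lambda^{1/5}$. The number of $n\in B_{d,s}$ with $\xi^*(n)\in J$ is a
  sum of independent indicator variables. Its mean is
  \begin{equation}
    \sum_{y\geq0}\PP(Y_1=y)\,\#\bigl(B_{d,s}\cap(J+y-\lfloor\mu\rfloor)\bigr).
  \end{equation}
  By Equation~\eqref{eq:sieve}, this is at most $(1+o(1))v$. By Chebyshev's
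  inequality for $Y_1$, it is equal to $(1+o(1))v$ if $J$ lies in $V_d$ at
  distance at least $\frac12\sqrt{\ell\lambda}$ from the ends. By Bernstein's
  inequality, a deviation of more than $v/\ell$ from the mean has probability
  at most $2\exp(-\lambda^{1/5}/(5\ell^2))$.

  With high probability all $Y_i$ are at most $2\lambda$, and then only the
  intervals within $3\lambda$ of $V_d$ can contain a point $\xi^*(n)$. This
  leaves $\lambda^{O(1)}$ triples $(d,s,J)$, so with high probability no such
  deviation occurs. We pass from $\xi^*$ to $\xi$ by
  Equation~\eqref{eq:xistar}, lengthening or shortening $[u-U,u)$ by
  $O(\ell^2)=o(U)$ at each end.
\end{proof}

Recall that $\sqrt{\ell\lambda}=o(M)$ and $\sum_s\kappa/s\leq1$. We apply
Equation~\eqref{eq:sigma} to each $F_{d,s}$, and conclude that with high
probability
\begin{equation}\label{eq:Sigma2}
  \Sigma_1=\Sigma_2+o(T),\qquad
  \Sigma_2=\sum_{d,s}\sum_{n\in B_{d,s}}(F_{d,s}-\sA F_{d,s})(\xi(n)).
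\end{equation}

\section{The major arcs}

Define the subsets of $\RR/\ZZ$
\begin{equation}
  \fM=\bigcup_{1\leq q\leq Q}\bigl\{\alpha:\ \|q\alpha\|\leq Q^2/M\bigr\},
  \qquad\fN=\fM-\fM .
\end{equation}
The set $\fM$ contains $0$, and is a union of at most $Q^2$ arcs of length at
most $2Q^2/M$. So $\fM\subset\fN$ and $\Leb(\fN)\leq4Q^6/M$. We split
\begin{equation}\label{eq:split}
  F_{d,s}-\sA F_{d,s}=F^+_{d,s}+F^-_{d,s},\qquad
  \widehat{F^+_{d,s}}=\Un_\fM\,(1-K)\,\widehat{F_{d,s}} .
\end{equation}
The sum of the two pieces is $O(1)$. We do not claim this for each piece, but by
Parseval's identity
\begin{equation}\label{eq:l2}
  \sum_u|F^\pm_{d,s}(u)|^2=O(M).
\end{equation}

We quote Lemma~2.2 and Theorem~2.3 of \cite{mrt}, with slightly stronger
hypotheses. Let $x'$ be large, let $10\leq H\leq\log x'$, and suppose that
\begin{equation}\label{eq:mrtrange}
  (\log H)^5\leq W\leq\min\bigl(H^{1/250},(\log x')^{1/125}\bigr).
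\end{equation}
There is a set $\cS$, depending only on $x'$, $H$ and $W$, which consists of all
but $O(x'\log W/\log H)$ of the integers of $[1,x']$, and has the following
property. Let $h$ be multiplicative with $|h|\leq1$. Assume that
\begin{equation}\label{eq:pretend}
  \sum_{p\leq x'}\frac{1-\re\bigl(h(p)\overline\chi(p)p^{-\ii y}\bigr)}p\geq3\log W
\end{equation}
for all real $|y|\leq x'$ and all Dirichlet characters $\chi$ of modulus at most
$(\log x')^{1/125}$. Then, for every real $\alpha'$,
\begin{equation}\label{eq:mrt}
  \int_\RR\Bigl|\sum_{\substack{v\leq n\leq v+H\\n\in\cS}}h(n)\ee(\alpha'n)\Bigr|\,\rd v
  =O\Bigl(\frac{(\log H)^{1/4}\log\log H}{W^{1/4}}Hx'\Bigr).
\end{equation}

For each admissible $t$ we use this with our parameter $W$, with $H=L/t$ and with
$x'=3Dx/t$. We have $M/Q\leq H\leq M$ and $3x/Q\leq x'\leq3x$, so the conditions
on the parameters are met. Let $\cS_t$ be the resulting set. A site $i$ is
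\emph{typical} if $(N+i)/t_i\in\cS_{t_i}$. Let $B^\circ_{d,s}$ be the set of
$n\in B_{d,s}$ whose site is typical.

\begin{prop}\label{prop:major}
  With high probability, the sites which are not typical have total weight
  $o(T)$, and every admissible pair satisfies
  \begin{equation}\label{eq:major}
    \sum_{n\in B^\circ_{d,s}}F^+_{d,s}(\xi(n))=O\Bigl(\frac M{Q^2}\Bigr),\qquad
    \sum_{n\in B^\circ_{d,s}}\bigl|F^+_{d,s}(\xi(n))\bigr|^2=O\Bigl(\frac\kappa sM\Bigr).
  \end{equation}
\end{prop}
\begin{proof}
  A given integer lies in $(N/t,(N+L)/t]$ with probability at most $L/(2Dx)$,
  and $\log W/\log H=O(\ell^{-1/2})$. So the expected number of non-typical
  sites with $t_i=t$ is $O(\ell^{-1/2}L/t)$. The first claim follows from
  Equation~\eqref{eq:sumt} and Markov's inequality.

  Put $R_{d,s}(\alpha)=\sum_{n\in B^\circ_{d,s}}\ee(\alpha\xi(n))$ and $t=ds$.
  Let $h_\alpha$ be the multiplicative function equal to $\ee(-\alpha f(n))$ at
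  rough $n$, and to zero elsewhere. Writing $n=sn'$, we find for every real $v$
  with $N<tv<N+1$ that
  \begin{equation}\label{eq:Rshort}
    |R_{d,s}(\alpha)|\leq
    \Bigl|\sum_{\substack{v\leq n'\leq v+H\\n'\in\cS_t}}h_\alpha(n')\ee(\alpha sn')\Bigr|,
  \end{equation}
  with equality unless $V_d$ is empty.

  We check Equation~\eqref{eq:pretend} for $h_\alpha$ when
  $\|\alpha\|\geq\lambda^{-1/3}$. Its terms are non-negative, and we keep only
  the primes above $x''=\exp((\log x')^{3/4})$, at which
  $h_\alpha(p)=\ee(-\alpha)$. The Vinogradov--Korobov zero-free region gives, as
  in \cite[\S1.1]{mrt} and uniformly for our $\chi$ and $y$,
  \begin{equation}
    \sum_{x''<p\leq x'}\frac{\overline\chi(p)}{p^{1+\ii y}}
    =\Un_{\chi\text{ principal}}\int_{\log x''}^{\log x'}e^{-\ii yv}\frac{\rd v}v+O(1).
  \end{equation}
  Up to $O(1)$, the integral equals that of $1/v$ over the part of the range
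  where $|y|v\leq1$. This is a real number between $0$ and
  $\frac14\log\log x'$. The left-hand side of Equation~\eqref{eq:pretend} is
  therefore at least
  \begin{equation}
    \tfrac14\bigl(1-\max(0,\cos2\pi\alpha)\bigr)\log\log x'-O(1).
  \end{equation}
  This is at least a positive constant times $\lambda^{1/3}$, so it exceeds
  $3\log W=3\sqrt\ell$.

  For these $\alpha$, Equations~\eqref{eq:mrt} and \eqref{eq:Rshort} give
  $\EE|R_{d,s}(\alpha)|=O(MW^{-1/5})$. For $\|\alpha\|<\lambda^{-1/3}$ we have
  instead $1-K(\alpha)=O(\lambda^{-1/12})$ and $|R_{d,s}(\alpha)|\leq M+1$. There
  are at most $DQ$ admissible pairs, so
  \begin{equation}
    \EE\sum_{d,s}\int_\fN|1-K(\alpha)|\,|R_{d,s}(\alpha)|\,\rd\alpha
    =O(DQ^7W^{-1/5})=o(Q^{-2}).
  \end{equation}
  With high probability, each of these integrals is thus at most $Q^{-2}$. On
  that event, Fourier inversion shows that
  \begin{equation}\label{eq:phi}
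    \Bigl|\sum_{n\in B^\circ_{d,s}}(\phi-\sA\phi)(\xi(n))\Bigr|
    \leq Q^{-2}\|\widehat\phi\,\|_\infty
  \end{equation}
  for every function $\phi$ whose Fourier transform is bounded and vanishes
  outside $\fN$.

  We first take $\widehat\phi=\Un_\fM\widehat{F_{d,s}}$, which is $O(M)$. This
  gives the first estimate in Equation~\eqref{eq:major}. We then take
  $\phi=|F^+_{d,s}|^2$. Its transform vanishes outside $\fN$, and is $O(M)$ by
  Equation~\eqref{eq:l2}. As $\phi\geq0$, Equations~\eqref{eq:phi} and
  \eqref{eq:sigma} and Proposition~\ref{prop:coarse} give
  \begin{equation}
    \sum_{n\in B^\circ_{d,s}}\phi(\xi(n))
    \leq\sum_u\phi(u)\sigma_{d,s}(u)+O\Bigl(\frac M{Q^2}\Bigr)
    =O\Bigl(\frac\kappa sM\Bigr),
  \end{equation}
  where we used $\kappa/s\geq Q^{-2}$.
\end{proof}

\section{The minor arcs}

It is here that the overlap of the dilated windows is used. Let $t$ be
admissible, let $n'$ be an integer in $(N/t,(N+L)/t]$, and let $y\in\ZZ$. Define
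\begin{equation}\label{eq:Gamma}
  \Gamma_t(n',y)=\sum_{\substack{d\in\cD\\ds=t}}
    F^-_{d,s}\bigl(sn'+\lfloor\mu\rfloor-f(s)-y\bigr).
\end{equation}
For a site $i$, write $\Gamma_i(y)=\Gamma_{t_i}((N+i)/t_i,y)$. By
Equation~\eqref{eq:xiX}, $\Gamma_i(X_i)$ is the sum of the terms
$F^-_{d,s}(\xi(n))$ attached to that site. We call the site \emph{exceptional}
if $|\Gamma_i(X_i)|>\ve\Delta_i$.

\begin{prop}\label{prop:minor}
  With high probability, the exceptional sites have total weight at most
  $3\ve T$.
\end{prop}
\begin{proof}
  We show first that the $\Delta(t)$ terms of Equation~\eqref{eq:Gamma} are
  nearly orthogonal. By Parseval's identity,
  \begin{equation}
    \sum_y|\Gamma_t(n',y)|^2
    =\int_{\alpha\notin\fM}\Bigl|\sum_sc_s(\alpha)\ee(\alpha sn')\Bigr|^2\rd\alpha,
  \end{equation}
  where $s$ runs over the quotients $t/d$, and $c_s$ does not depend on $n'$ and
  has the same modulus as the transform of $F^-_{t/s,s}$. We expand the square
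  and sum over $n'$. If $s\neq s'$, then $0<|s-s'|<Q$, so
  $\|(s-s')\alpha\|>Q^2/M$ and the geometric sum over $n'$ has modulus at most
  $M/Q^2$. There are fewer than $Q$ values of $s$, and $L/t\geq M/Q$. With
  Equation~\eqref{eq:l2} we obtain
  \begin{equation}\label{eq:orth}
    \sum_{n'}\sum_y|\Gamma_t(n',y)|^2
    \leq\Bigl(\frac Lt+1+\frac MQ\Bigr)\sum_s\int_0^1|c_s(\alpha)|^2\rd\alpha
    =O\Bigl(\frac Lt\,M\Delta(t)\Bigr).
  \end{equation}

  Call a site $i$ \emph{wide} if more than $M\ell^{-C/2}$ integers $y$ satisfy
  $|\Gamma_i(y)|>\ve\Delta_i$. Since $\Delta(t)\geq\ell^C$,
  Equation~\eqref{eq:orth} shows that there are $O(\ve^{-2}\ell^{-C/2}L/t)$ wide
  sites with $t_i=t$. By Equation~\eqref{eq:sumt}, the wide sites always have
  total weight $o(T)$. Put
  \begin{equation}\label{eq:B}
    \cB_i=\begin{cases}\emptyset&\text{if $i$ is wide},\\
      \{y\in\ZZ:\ |\Gamma_i(y)|>\ve\Delta_i\}&\text{otherwise}.\end{cases}
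  \end{equation}
  An exceptional site is either wide, or such that $X_i\in\cB_i$.

  Now condition on $\rho$. By Equations~\eqref{eq:xiX}, \eqref{eq:G} and
  \eqref{eq:F}, the function $u\mapsto F_{d,s}(\lfloor N/d\rfloor+u)$ is
  determined by the values $X_j$ at the sites $j$ with $t_j\prec ds$. The same
  is true of $F^-_{d,s}$, because Fourier multipliers commute with translations.
  Moreover $(N+i)/d-\lfloor N/d\rfloor$ depends only on $\rho$. Hence
  $\Gamma_i$, and with it $\cB_i$, is a deterministic function of the values
  $X_j$ at the sites which precede $i$.

  The formulas which define this function make sense for arbitrary integer
  values of the $X_j$. By Equation~\eqref{eq:B}, they always produce a set with
  at most $M\ell^{-C/2}$ elements. Any translate of such a set contains $Y_i$
  with probability at most
  \begin{equation}
    M\ell^{-C/2}\lambda^{-1/2}\leq\ell^{2-C/2}=\ell^{-4/\ve}.
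  \end{equation}
  We apply Proposition~\ref{prop:hit} to the sites in their order, with
  $\cZ=\ZZ\cap[0,\ell^2]$ and $\beta=\ell^{-4/\ve}$. The weights are
  non-increasing, and $\eta=O(\ell^{-2})$. By Proposition~\ref{prop:model}, the
  actual sequence $(X_i)$ is with high probability one of the sequences covered.
  The sites with $X_i\in\cB_i$ then have total weight at most $2\ve T$, by
  Equation~\eqref{eq:weight}.
\end{proof}

\section{Proof of the Poisson law}

We work on the event, of probability $1-o(1)$, where Equation~\eqref{eq:Sigma2}
and the conclusions of Propositions~\ref{prop:telescope}, \ref{prop:major} and
\ref{prop:minor} all hold. By Equation~\eqref{eq:split},
\begin{equation}
  \Sigma_0=\sum_{d,s}\sum_{n\in B_{d,s}}
    \bigl(F^+_{d,s}+F^-_{d,s}\bigr)(\xi(n))+o(T).
\end{equation}
We group the terms by site. The site $i$ carries at most $\Delta_i$ terms, and
each of them is $O(1)$. So the sites which are exceptional or not typical
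contribute $O(\ve T)$.

Consider the remaining sites, which are typical and not exceptional. There, the
functions $F^-_{d,s}$ contribute at most $\sum_i\ve\Delta_i\leq2\ve T$ in
absolute value. The contribution of the functions $F^+_{d,s}$ is their sum over
all typical sites, minus their sum over the typical exceptional sites. By the
first estimate in Equation~\eqref{eq:major}, and since $s<Q$, the former sum is
$O(T/Q)$. The latter has at most $3\ve T$ terms. By the Cauchy--Schwarz
inequality and the second estimate in Equation~\eqref{eq:major}, it is
\begin{equation}
  O\Bigl((\ve T)^{1/2}\Bigl(\sum_{d,s}\frac\kappa sM\Bigr)^{1/2}\Bigr)
  =O(\sqrt\ve\,T).
\end{equation}

Thus $\Sigma_0=O(\sqrt\ve\,T)$ with high probability, and the implied constant
does not depend on $\ve$. Equation~\eqref{eq:reduction} now gives
\begin{equation}
  \limsup_{x\to\infty}\Bigl|\frac1x\sum_{m\leq x}\Phi(m)-e^{\Psi_0}\Bigr|=O(\sqrt\ve).
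\end{equation}
The left-hand side does not depend on $\ve$, so it is zero. This proves
Theorem~\ref{thm:poisson}, and with it Theorems~\ref{thm:main} and
\ref{thm:intro}.\qed

\end{document}
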